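\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\EE}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Av}{Av}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\title[AT transition in long-range spin glasses]{The de Almeida--Thouless transition in finite-dimensional long-range spin glasses}
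\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mean-field spin glasses keep their phase transition in an external field, along the de Almeida--Thouless (AT) line. Whether this can happen in finite dimensions has long been disputed. A standard test case is the Ising spin glass on $\Z^d$ with Gaussian couplings of variance decaying like $|x-y|^{-\alpha}$, placed in a Gaussian random field. We prove that this model has an AT transition for every $d\geq1$ and every $\alpha\in(d,2d)$, provided the couplings are sufficiently spread out. When $\alpha$ is close to $d$, the result holds for the pure power law. The spin glass susceptibility of a box with $N$ sites is bounded at high temperature, and it is at least $N\exp(-C(\log\log N)^2)$ beyond the mean-field AT line. In one dimension this covers the exponents $4/3<\alpha<2$, for which simulations have reached conflicting conclusions. The proof applies the symmetry breaking perturbation from mean-field models at the initial length scale, and reaches larger scales by synchronizing the overlaps of spatial blocks.
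\end{abstract}

\maketitle

\section{Introduction}

An external field removes the spin-flip symmetry of an Ising spin glass, yet the Sherrington--Kirkpatrick (SK) model still has a phase transition. It takes place on the line found by de Almeida and Thouless (AT) \cite{AT}. The two main theories of finite-dimensional spin glasses disagree about the fate of this line: it survives in the replica symmetry breaking picture, and it is absent in the droplet picture \cite{FH}. Much of the debate has been conducted in the long-range model of Kotliar, Anderson, and Stein \cite{KAS}, where the decay exponent of the couplings acts as a tunable dimension. Even there, simulations have not produced agreement \cite{KY,KLY,LPRR}.

This paper proves that the transition in a field exists in such models. Our initial estimate uses the method by which Bates, Sloman, and Sohn \cite{BSS}, following Toninelli \cite{Ton}, establish symmetry breaking in the multi-species SK model. They test a replica symmetric (RS) state with a weak Gaussian field, which has one amplitude per species and is averaged with an exponent $\zeta<1$, and they read off the instability from a Hessian. On a lattice, this calculation only sees distances at which mean-field theory is accurate. We reach every larger distance by comparing free energies and synchronizing overlaps, treating blocks of spins as species. We show that the instability loses only a logarithmic factor each time the strength of an added SK interaction is raised to a fixed power greater than one.

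The model is defined in Section \ref{definitions}, and Theorems \ref{thm:high} and \ref{thm:low} are stated in Section \ref{main_results}. The first is proved in Section \ref{sec:high}. The second, which is our main result, is proved in Sections \ref{sec:hessian}--\ref{sec:proof}. Earlier work is discussed in Section \ref{related}.

\subsection{The long-range model}\label{definitions}
Let $\Lambda=\{1,\dots,M\}^d$, where $M$ is a power of $2$, and let $N=M^d$. For $\sigma\in\{\pm1\}^\Lambda$, the Hamiltonian is
\begin{equation}\label{hamiltonian}
H(\sigma)=\sum_{\{x,y\}\subset\Lambda}\sqrt{K(x-y)}\,g_{xy}\sigma_x\sigma_y+\sum_{x\in\Lambda}(h+\sqrt u\,z_x)\sigma_x .
\end{equation}
Here the $g_{xy}$ and $z_x$ are independent standard normals, $h\geq0$, and $u>0$. The variances are given by $K(0)=0$ and
\begin{equation}\label{kernel}
K(x)=\beta^2\frac{\varphi_L(x)}{\sum_{y\in\Z^d\setminus\{0\}}\varphi_L(y)},\qquad \varphi_L(x)=(L^2+|x|^2)^{-\alpha/2},\qquad x\neq0,
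\end{equation}
where $\beta>0$ is the inverse temperature, $d<\alpha<2d$, and $L\geq0$. The pure power law of \cite{KAS} is the case $L=0$. The parameter $L$ spreads out the couplings without changing their decay exponent. All parameters stay fixed as $M\to\infty$.

Let $\Gamma_{xy}$ be the covariance of $\sigma_x$ and $\sigma_y$ under the Gibbs measure proportional to $e^{H(\sigma)}$. The \emph{spin glass susceptibility} is
\[
\chi_\Lambda=\frac1N\sum_{x,y\in\Lambda}\EE\,\Gamma_{xy}^2 .
\]
As in \cite{KY,LPRR}, the AT transition is the passage from bounded to divergent $\chi_\Lambda$. To describe correlations at a given distance, let $r\leq M$ be a power of $2$, let $\mathcal D_r$ be the partition of $\Lambda$ into cubes of side $r$, and set
\[
V_\Lambda(r)=\frac1{Nr^d}\sum_{B\in\mathcal D_r}\sum_{x,y\in B}\EE\,\Gamma_{xy}^2 .
\]
Thus $V_\Lambda(r)\in[0,1]$ and $\chi_\Lambda=NV_\Lambda(M)$.

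The corresponding SK model has $K\equiv\beta^2/N$. Its RS critical point $q_*$ solves
\begin{equation}\label{RS_condition}
q_*=\EE\tanh^2Y,\qquad Y=h+z\sqrt{u+\beta^2q_*},
\end{equation}
where $z$ is standard normal. The solution is unique. Indeed, with $x=u+\beta^2q_*$ the equation reads $(1-u/x)/\beta^2=x^{-1}\EE\tanh^2(h+z\sqrt x)$. The left side increases strictly in $x$, and the right side decreases by the Lata\l a--Guerra lemma \cite[Appendix A.14]{TalBook}.

\subsection{Statements of main results}\label{main_results}
The first result is a simple bound, included to exhibit the paramagnetic side of the transition.

\begin{thm}\label{thm:high}
If $a:=\beta^2\,\EE\sech^4(z\sqrt u)<1$, then $\chi_\Lambda\leq1/(1-a)$ for every $\Lambda$.
\end{thm}

The second result says that the mean-field AT condition forces correlations to decay more slowly than any power of the distance.

\begin{thm}\label{thm:low}
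Fix $d\geq1$ and $\alpha_1\in(d,2d)$. Assume that $\beta>0$, $h\geq0$, and $u>0$ satisfy
\begin{equation}\label{AT_condition}
\beta^2\,\EE\sech^4Y>1 .
\end{equation}
There is $\gamma_0>0$ with the following property. If
\begin{equation}\label{spread}
d<\alpha\leq\alpha_1\qquad\text{and}\qquad\gamma:=\frac{\alpha-d}{\max(L,1)}\leq\gamma_0,
\end{equation}
then there is $C<\infty$ such that for all large $M$ and every power of two $r\in[16,M]$,
\begin{equation}\label{main_bound}
V_\Lambda(r)\geq\exp\big(-C(\log\log r)^2\big).
\end{equation}
In particular, $\chi_\Lambda\geq N\exp(-C(\log\log N)^2)$.
\end{thm}

Condition \eqref{spread} holds for any given $\alpha\in(d,2d)$ once $L$ is large. It also holds for $L=0$ once $\alpha$ is close to $d$.

\begin{remark}
Hold the physical field fixed, so that $h=\beta h_0$ and $u=\beta^2u_0$ with $u_0>0$. Theorem \ref{thm:high} applies whenever $\beta\leq1$. For large $\beta$, the density of $Y$ on $[-1,1]$ is at least $c/\beta$, so \eqref{AT_condition} holds. Hence for every field strength, the model has an AT transition at a positive temperature as soon as $\gamma$ is small enough.
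\end{remark}

We outline the proof of Theorem \ref{thm:low}. Add to \eqref{hamiltonian} an SK interaction of strength $\tau$, and remove the amount of random field to which it would be equivalent in an RS state. The free energy then falls short of its RS value by an amount $\tau S(\tau)/4$, and $S(\tau)$ measures symmetry breaking. The Hessian condition \eqref{AT_condition} gives $S(\tau)\geq c>0$ for $\tau$ of order one. The central estimate is
\begin{equation}\label{recursion}
S(\tau)\leq C\log(1/\tau)\big(S(\tau^{1+\kappa})+\tau^\kappa\big)
\end{equation}
for some $\kappa>0$. It rests on the fact that the couplings inside a block of $n$ sites contain an SK interaction of strength $t\asymp n^{1-\alpha/d}$. All errors are negative powers of $tn$, and $tn\to\infty$ exactly when $\alpha<2d$. Iterating \eqref{recursion} bounds $S(\tau)$ from below for very small $\tau$, and a last comparison returns to the unperturbed model.

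\subsection{Related results for finite-dimensional spin glasses}\label{related}
For $d=1$, the zero-field transition is expected to have mean-field exponents when $1<\alpha\leq4/3$ and non-mean-field exponents when $4/3<\alpha<2$ \cite{KAS}. There is no transition for $\alpha>2$ \cite{COE}. Simulations in a Gaussian random field by Katzgraber and Young \cite{KY}, and in a diluted version by Katzgraber, Larson, and Young \cite{KLY}, found an AT line only in the mean-field range. Moore and Bray \cite{MB} argued for the same conclusion by renormalization. Leuzzi, Parisi, Ricci-Tersenghi, and Ruiz-Lorenzo \cite{LPRR} reported a transition in the diluted model at $\alpha=1.4$ and $\alpha=1.5$. The droplet argument predicts no AT line for any $\alpha>1$; see \cite{Mon}. A recent study at zero temperature is \cite{APPR}. Theorem \ref{thm:low} shows that no argument based on the exponent alone can exclude the transition anywhere in $1<\alpha<2$.

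The closest rigorous work is that of Franz and Toninelli \cite{FT1,FT2}. They proved that the free energy converges to that of the SK model in the Kac limit, and obtained mean-field order on the scale of the interaction range. They left open the behavior at larger distances for a fixed interaction. Proposition \ref{prop:start} uses a version of their free energy comparison. Spin glass order at positive temperature has been proved on Migdal--Kadanoff lattices; see Pei \cite{Pei} and the references there. We know of no earlier proof of an AT transition for an Ising spin glass on $\Z^d$ whose pair couplings have summable variances.

Several of our tools have precedents. Gaussian interpolation is used as in Guerra and Toninelli \cite{GT}. Synchronization of the overlaps of different species is due to Panchenko \cite{Pan}, and its relevance to finite dimensions is discussed in \cite{FPR}. Mourrat \cite{Mou} synchronized overlaps with a hierarchical external field, and Boursier and Mourrat \cite[Theorem 5.1]{BM} give a quantitative estimate of that type; see also \cite{EK}. Lemma \ref{lem:sync} is such an estimate for an arbitrary reference measure, and its first step resembles the covariance bound in \cite{EM}. The proof of Theorem \ref{thm:high} uses a conditioning identity in the manner of \cite{ABSY}. The main new step is the combination of Propositions \ref{prop:tangent} and \ref{prop:descent}, which yields \eqref{recursion}.

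\subsection{Challenges with long-range order}
The Gibbs variance of the overlap has expectation at least $\chi_\Lambda/N$, so it too decays more slowly than any power of $N$. We do not prove that it stays bounded away from zero. The loss comes from Lemma \ref{lem:monotone}: the overlaps of different blocks increase together, but we cannot show that they have the same distribution. We also do not locate the transition exactly, or treat $L=0$ when $\alpha$ is far from $d$. Nearest-neighbor models are outside the method, which uses the long bonds at every scale.

\subsection{Uniform fields}
The variance $u$ may be arbitrarily small, but the proof needs $u>0$ because it removes part of the random field. A purely uniform field is therefore not covered. The simulations \cite{KY,KLY,LPRR} also use random fields.

\section{Boundedness of susceptibility}\label{sec:high}

\begin{proof}[Proof of Theorem \ref{thm:high}]
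Consider all models obtained from \eqref{hamiltonian} by restricting to a set $U\subset\Lambda$ and replacing $h$ with arbitrary deterministic, site-dependent fields. Let $G(x,y)\leq1$ be the supremum of $\EE\,\Gamma_{xy}^2$ over those models with $x,y\in U$.

Fix one such model and $x\neq y$. Write $g=(g_{xv})_{v\in U\setminus\{x\}}$. Let $f(g)$ be the magnetization at $y$ in the model on $U\setminus\{x\}$ whose fields are shifted by $\sqrt{K(x-v)}\,g_{xv}$. Conditioning on $\sigma_x$ gives
\[
\Gamma_{xy}=\sech^2(z_x\sqrt u+\xi)\,\frac{f(g)-f(-g)}2,
\]
where the cavity field $\xi$ and the function $f$ do not depend on $z_x$. A convolution of even log-concave functions is maximal at the origin, so the average of $\sech^4(z_x\sqrt u+\xi)$ over $z_x$ is at most $a/\beta^2$. The second moment in $g$ of the odd part of $f$ is at most the variance of $f$ in $g$. By the Gaussian Poincar\'e inequality,
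\[
G(x,y)\leq\frac a{\beta^2}\sum_{v\in\Lambda}K(x-v)G(v,y),\qquad x\neq y .
\]
Summing over $x$ gives $\sum_xG(x,y)\leq1+a\sum_vG(v,y)$, and the claim follows.
\end{proof}

\section{Hessian condition at the mean-field scale}\label{sec:hessian}

In this section we define $S(\tau)$ and bound it from below for $\tau$ of order one.

\subsection{A measure of symmetry breaking}
For $B\subset\Lambda$, define the overlaps
\[
R_B=R_B(\sigma^1,\sigma^2)=\frac1{|B|}\sum_{x\in B}\sigma^1_x\sigma^2_x,\qquad R=R_\Lambda .
\]
Let $\mu$ be a positive measure on $\{\pm1\}^\Lambda$. Let $H_c$ be a centered Gaussian process whose covariance $c(\sigma^1,\sigma^2)$ is constant on the diagonal. We use the normalized free energy
\[
\F_\mu(c)=\frac1N\Big(\EE\log\sum_\sigma\mu(\sigma)e^{H_c(\sigma)}-\frac{c(\sigma,\sigma)}2\Big).
\]
A constant term in $c$ corresponds to a centered variable that does not depend on $\sigma$. Such a variable does not affect the expectation, and we omit it from $H_c$. Gaussian interpolation gives
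\[
\F_\mu(c')-\F_\mu(c)=-\frac1{2N}\int_0^1\EE\big\la(c'-c)(\sigma^1,\sigma^2)\big\ra_s\,ds,
\]
where $\sigma^1,\sigma^2$ are independent samples from the Gibbs measure with covariance $(1-s)c+sc'$. In particular, for any real $b$,
\begin{equation}\label{comparison}
c\leq c'+2bN\ \text{ pointwise}\quad\implies\quad\F_\mu(c')\leq\F_\mu(c)+b .
\end{equation}

For $\tau>0$ and $q\in[0,1]$, put
\[
c_{\tau,q}=\frac{\tau N}2(R-q)^2,\qquad D_q(\mu,\tau)=\frac4\tau\Big[\F_\mu(\tau NR)-\F_\mu(\tau NR+c_{\tau,q})\Big].
\]
Adding $c_{\tau,q}$ to a covariance introduces an SK interaction of strength $\tau$ and lowers the field variance by $\tau q$. By \eqref{comparison}, $D_q$ lies in $[0,4]$ and is $4$-Lipschitz in $q$. It is unchanged when $\mu$ is multiplied by a constant. For $\tau\leq u$, let $\mu_\tau=e^H$ be the random measure given by \eqref{hamiltonian} with $u$ replaced by $u-\tau$, and define
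\[
S(\tau)=\EE\min_{q\in[0,1]}D_q(\mu_\tau,\tau).
\]
The minimum can be exchanged with an expectation at a small cost.

\begin{lemma}\label{lem:exchange}
Let $H'$ be a centered Gaussian process with variance at most $vN$. There is an absolute constant $C$ such that for $0<\eps\leq1/2$,
\[
0\leq\min_q\EE D_q(\mu e^{H'},\tau)-\EE\min_qD_q(\mu e^{H'},\tau)\leq4\eps+\frac C\tau\sqrt{\frac{v\log(1/\eps)}N}.
\]
\end{lemma}

\begin{proof}
Each $D_q(\mu e^{H'},\tau)$ is a Lipschitz function of the underlying standard normals, with constant $8\tau^{-1}\sqrt{v/N}$. Restrict $q$ to a grid of mesh $\eps$, and apply Gaussian concentration with a union bound.
\end{proof}

\subsection{Input from the SK model}
Let $\nu$ be a probability measure on $[0,1]$ supported on $q_0<\dots<q_k$, and set $\zeta_\ell=\nu([0,q_{\ell-1}])$. With independent standard normals $\eta_\ell$, define
\[
X_k=\log2\cosh\Big(h+\eta_0\sqrt{u+\beta^2q_0}+\beta\sum_{\ell=1}^k\eta_\ell\sqrt{q_\ell-q_{\ell-1}}\Big),\qquad X_{\ell-1}=\frac1{\zeta_\ell}\log\EE_{\eta_\ell}e^{\zeta_\ell X_\ell}.
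\]
In our normalization, the Parisi functional is
\begin{equation}\label{parisi}
\PP_{\beta^2,u}(\nu)=\EE X_0-\frac{u+\beta^2q_k}2+\frac{\beta^2}4\int p^2\,\nu(dp).
\end{equation}
Write $\F_h$ for $\F_\mu$ when $\mu(\sigma)=\exp(h\sum_x\sigma_x)$. Let $F_n^{\rm SK}(\beta^2,u)$ be the value of $\F_h$ on $n$ spins with covariance $n(\beta^2R^2/2+uR)$. We use three standard facts \cite{Gue,Tal}, which are presented with i.i.d.\ random fields in \cite[Chapter 14]{TalBook}.
\begin{itemize}
\item[(i)] $F_n^{\rm SK}(\beta^2,u)\leq\PP_{\beta^2,u}(\nu)$ for all $n$, all $\nu$, and all $u\geq0$.
\item[(ii)] $F_n^{\rm SK}(\beta^2,u)\to\inf_\nu\PP_{\beta^2,u}(\nu)$ as $n\to\infty$.
\item[(iii)] $\PP_{\beta^2,u}$ is Lipschitz in the Wasserstein distance $W_1$.
\end{itemize}
Abbreviate $\PP=\PP_{\beta^2,u}$.

\begin{lemma}\label{lem:AT}
If \eqref{AT_condition} holds, then there is $v_*>0$ such that every $\nu$ with $\PP(\nu)\leq\inf\PP+v_*$ has variance at least $v_*$.
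\end{lemma}

\begin{proof}
The derivative of $\PP(\delta_q)$ is $\frac{\beta^2}2\big(q-\EE\tanh^2(h+z\sqrt{u+\beta^2q})\big)$. It is negative at $0$ and positive at $1$, so $\delta_{q_*}$ is the best point mass.

We now repeat the calculation of \cite{Ton} and \cite[Lemma 3.1]{BSS} with a random field. For $p\geq q_*$, let $Y_p=Y+\beta z'\sqrt{p-q_*}$, and let $\EE'$ average over the independent standard normal $z'$. The derivative of $\PP(\zeta\delta_{q_*}+(1-\zeta)\delta_p)$ at $\zeta=1$ is
\[
W(p)=\EE\Big[\frac{\EE'\cosh Y_p\log\cosh Y_p}{\EE'\cosh Y_p}-\log\EE'\cosh Y_p\Big]-\frac{\beta^2}4(p^2-q_*^2).
\]
Integration by parts shows that
\[
\frac{\partial}{\partial p}\frac{\EE'f(Y_p)}{\EE'\cosh Y_p}=\frac{\beta^2}2\,\frac{\EE'(f''-f)(Y_p)}{\EE'\cosh Y_p}.
\]
For $f=\cosh\cdot\log\cosh$ we have $f''-f=\cosh+\sinh\cdot\tanh$, and for $f=\sinh\cdot\tanh$ we have $f''-f=2\sech^3$. Together with \eqref{RS_condition}, this gives
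\[
W(q_*)=W'(q_*)=0,\qquad W''(q_*)=\frac{\beta^2}2\big(\beta^2\EE\sech^4Y-1\big)>0 .
\]
Thus $W(p)>0$ for some $p>q_*$, and taking $\zeta$ slightly below $1$ shows $\inf\PP<\min_q\PP(\delta_q)$. By (iii), near-minimizers of $\PP$ stay a positive $W_1$ distance away from all point masses. This bounds their variance from below.
\end{proof}

To compare with the SK model, we need the following estimate on
\[
c_K=\frac12\sum_{x,y\in\Lambda}K(x-y)\sigma_x^1\sigma_x^2\sigma_y^1\sigma_y^2+uNR,
\]
the covariance of \eqref{hamiltonian}. Its elementary proof is postponed to Appendix \ref{appendix}.

\begin{lemma}\label{lem:kac}
There is $C=C(d,\beta)$ such that for every power of two $r_0\leq M$,
\[
N\Big(\frac{\beta^2}2R^2+uR\Big)-(C\gamma+o(1))N\leq c_K\leq\sum_{B\in\mathcal D_{r_0}}|B|\Big(\frac{\beta^2}2R_B^2+uR_B\Big)+Cr_0\gamma N .
\]
Here $o(1)\to0$ as $M\to\infty$ with $K$ fixed, uniformly in $\sigma^1,\sigma^2$.
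\end{lemma}

\begin{prop}\label{prop:start}
Assume \eqref{AT_condition}. There is $s_*=s_*(\beta,h,u)>0$ with the following property. For each $\tau_-\in(0,u]$ there is $\gamma_0>0$ such that if $\gamma\leq\gamma_0$ and $M$ is large, then $S(\tau)\geq s_*$ for all $\tau\in[\tau_-,u]$.
\end{prop}

\begin{proof}
Given $\nu$, $\tau$, and $q$, let $\nu'$ be the image of $\nu$ under $p\mapsto p'=(\beta^2p+\tau q)/(\beta^2+\tau)$. Then $(u-\tau q)+(\beta^2+\tau)p'=u+\beta^2p$. The first two terms of \eqref{parisi} are therefore the same for $\PP(\nu)$ and for $\PP_{\beta^2+\tau,u-\tau q}(\nu')$, and so
\[
\PP_{\beta^2+\tau,u-\tau q}(\nu')-\frac{\tau q^2}4=\PP(\nu)-\frac{\beta^2\tau}{4(\beta^2+\tau)}\int(p-q)^2\,\nu(dp).
\]
By Lemma \ref{lem:kac}, \eqref{comparison}, and (i), the left side is at least $\F_h(c_K+c_{\tau,q})-C\gamma-o(1)$. Let $\nu$ run through a minimizing sequence. Lemma \ref{lem:AT} gives
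\[
\F_h(c_K+c_{\tau,q})\leq\inf\PP-\frac{\tau\beta^2v_*}{4(\beta^2+u)}+C\gamma+o(1),
\]
uniformly in $q$ and $\tau\leq u$. The other half of Lemma \ref{lem:kac} gives $\F_h(c_K)\geq F^{\rm SK}_{r_0^d}(\beta^2,u)-Cr_0\gamma$. Moreover,
\[
\EE D_q(\mu_\tau,\tau)=\frac4\tau\big[\F_h(c_K)-\F_h(c_K+c_{\tau,q})\big].
\]
Set $s_*=\beta^2v_*/(3(\beta^2+u))$. Choose $r_0$ large using (ii), then $\gamma_0$ small, and then $M$ large. We obtain $\EE D_q(\mu_\tau,\tau)\geq2s_*$ for all $q$ and all $\tau\in[\tau_-,u]$. Lemma \ref{lem:exchange} with $\eps=1/N$ completes the proof.
\end{proof}

\section{Passing symmetry breaking to larger scales}\label{sec:scales}

This section treats an arbitrary deterministic measure $\mu$, to which we add SK interactions inside blocks. Later, $\mu$ will contain the remainder of the Hamiltonian. All constants $C$ in this section are absolute.

\subsection{Blocks as species}
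Let $n\geq1$. An \emph{$n$-frame} is a list of partitions $\mathcal P_1,\dots,\mathcal P_J$ of $\Lambda$ such that every block has at least $Jn$ sites and is a union of blocks of $\mathcal P_1$. (Allowing $J>1$ keeps the estimates uniform as $\alpha\searrow d$.) The index $B$ will run over the blocks of all $J$ partitions. Define
\[
\pi_B=\frac{|B|}{JN},\qquad\Av x_B=\sum_B\pi_Bx_B .
\]
Then $\sum_B\pi_B=1$, $\Av R_B=R$, and $N\pi_B\geq n$. In particular there are at most $N/n$ blocks.

Fix an $n$-frame and $t>0$. For $\tau\leq t$, let
\begin{equation}\label{block_defs}
c^t=tN\Av\Big(\frac{R_B^2}2+R_B\Big),\quad F_q(\tau)=\F_\mu(c^t+c_{\tau,q}),\quad S^\mu(\tau)=\min_q\frac4\tau\big[F(0)-F_q(\tau)\big],
\end{equation}
where $F(0)=\F_\mu(c^t)$. By \eqref{comparison}, $F_q$ is nonincreasing and $F_q(\tau)\geq F(0)-\tau$.

For $0\leq\tau\leq t/2$, we realize the covariance $c^t+c_{\tau,q}$ by the Hamiltonian
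\begin{equation}\label{block_hamiltonian}
H_{\tau,q}=\sum_B\sum_{p=1}^2\sqrt{t_p}\,Y_{B,p}+\sqrt\tau\,Y_\Lambda,\qquad t_1=t-\tau q,\quad t_2=t .
\end{equation}
Here $Y_{B,p}$ and $Y_\Lambda$ are independent centered Gaussian processes with covariances $N\pi_BR_B^p/p$ and $NR^2/2$. Let $Z=\sum_\sigma\mu(\sigma)e^{H_{\tau,q}(\sigma)}$.

\subsection{The symmetry breaking field}
Take an integer $k\geq1$ and a number $b\geq0$, and let $\zeta_\ell=\ell/k$. For $1\leq\ell\leq k$ and $A\in\mathcal P_1$, let the amplitudes $\lambda_{\ell,A}$ be independent and uniform on $[b,2b]$. Let $\eta_1,\dots,\eta_k$ be independent standard Gaussian vectors in $\mathbb R^\Lambda$. Define
\begin{align*}
X_k&=\log\sum_\sigma\mu(\sigma)\exp\Big(H_{\tau,q}(\sigma)+\sum_{\ell=1}^k\sum_{A\in\mathcal P_1}\lambda_{\ell,A}\sum_{x\in A}\eta_{\ell,x}\sigma_x\Big),\\
X_{\ell-1}&=\frac1{\zeta_\ell}\log\EE_{\eta_\ell}e^{\zeta_\ell X_\ell},\qquad 1\leq\ell\leq k .
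\end{align*}
By Jensen's inequality,
\begin{equation}\label{probe_cost}
\log Z\leq X_0\leq\log Z+2kb^2N .
\end{equation}

From now on $\EE$ averages over the processes $Y$ and the amplitudes $\lambda$. Given these, let $Q$ be the following law of $(\eta_1,\dots,\eta_k,\sigma)$. The $\eta$'s have density $\prod_\ell e^{\zeta_\ell(X_\ell-X_{\ell-1})}$ with respect to Gaussian measure, and $\sigma$ is then drawn from the Gibbs measure associated with $X_k$. For $0\leq\ell<k$, let $Q_\ell$ denote conditional expectation given $\eta_1,\dots,\eta_\ell$, so that $Q_0=Q$. Let $Q_k$ be the identity, and let $\Delta_j=Q_j-Q_{j-1}$.

Suppose a term $s\phi$ is added to the exponent in $X_k$, where $\phi=\phi(\eta,\sigma)$ grows at most linearly in $\eta$. Downward induction on $\ell$, starting from $\zeta_k=1$, gives
\begin{equation}\label{derivatives}
\partial_sX_\ell=Q_\ell\phi,\qquad\partial_s^2X_\ell=\sum_{j>\ell}\zeta_j\,Q_\ell(\Delta_j\phi)^2,\qquad0\leq\ell<k .
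\end{equation}
In particular, $X_0$ is convex in the coefficients of \eqref{block_hamiltonian}.

We sample two replicas as follows. Choose $\ell$ uniformly from $\{0,\dots,k-1\}$, draw $\eta_1,\dots,\eta_\ell$ under $Q$, and then draw $\sigma^1,\sigma^2$ independently from the conditional law of $\sigma$. Write $\la\cdot\ra$ for the resulting average. For $\phi=\phi(\sigma)$, summation by parts gives
\begin{equation}\label{two_replicas}
\sum_{j=1}^k\zeta_j\,Q(\Delta_j\phi)^2=Q\phi^2-\la\phi(\sigma^1)\phi(\sigma^2)\ra .
\end{equation}
When $k=1$ and $b=0$, the two replicas are independent samples from the Gibbs measure proportional to $\mu e^{H_{\tau,q}}$.

Let $m_\ell=Q_\ell\sigma$, a martingale with $m_k=\sigma$. For each block, set
\[
a_{B,\ell}=\frac1{|B|}\sum_{x\in B}m_{\ell,x}^2,\qquad f_B(\ell)=Qa_{B,\ell}.
\]
The function $f_B$ is nondecreasing with values in $[0,1]$. For $\ell<k$, it is the mean of $R_B$ given the level $\ell$. Let $v_{B,\ell}$ be the variance of $R_B$ given $\ell$ and $\eta_1,\dots,\eta_\ell$. The failure of $R_B$ to be determined by the level is measured by
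\begin{equation}\label{rho_def}
\rho_B=\big\la(R_B-f_B(\ell))^2\big\ra=\frac1k\sum_{\ell=0}^{k-1}\big(Qv_{B,\ell}+\Var_Qa_{B,\ell}\big),\qquad\rho=\Av\EE\rho_B\leq1 .
\end{equation}
We will use the following identity. If $\psi^1,\psi^2$ are i.i.d.\ random vectors with mean $m$ and covariance $\Gamma$, then
\begin{equation}\label{inner_product}
\Var(\psi^1\cdot\psi^2)=\|\Gamma\|_{\rm F}^2+2m^{\intercal}\Gamma m\leq2\|\Gamma\|_{\rm op}\big(\tr\Gamma+|m|^2\big),
\end{equation}
where $\|\cdot\|_{\rm F}$ is the Frobenius norm.

\begin{lemma}\label{lem:sync}
If $b^2n\geq k^4$, then $\rho\leq22/k$.
\end{lemma}

\begin{proof}
By convexity it suffices to bound $\EE\rho_B$ for $B\in\mathcal P_1$. Fix such a block and drop it from the notation $a_{B,\ell}$, $v_{B,\ell}$, $f_B$.

\emph{Step 1: the first term in \eqref{rho_def}.} Let $\Gamma_\ell$ be the covariance matrix of $\sigma$ under $Q_\ell$. For $\ell<k$, let $G_\ell$ be the Hessian of $X_\ell$ with respect to an external field. By \eqref{derivatives},
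\begin{equation}\label{field_hessian}
G_\ell=\sum_{j>\ell}\zeta_j\,Q_\ell\big[\Delta_j\sigma\,(\Delta_j\sigma)^\intercal\big]\succeq\frac1k\Gamma_\ell .
\end{equation}
For $1\leq\ell<k$, the conditional density of $\eta_\ell$ under $Q_{\ell-1}$ is proportional to $e^{-U}$, where $U=|\eta_\ell|^2/2-\zeta_\ell X_\ell$. Integration by parts gives $Q_{\ell-1}\nabla^2U=Q_{\ell-1}[\nabla U\nabla U^\intercal]\succeq0$. Here $\nabla^2U=I-\zeta_\ell DG_\ell D$, and $D\succeq bI$ is the diagonal matrix of amplitudes. Hence $Q_{\ell-1}\Gamma_\ell\preceq k^2b^{-2}I$. This also holds for $\ell=k$, since $\Gamma_k=0$. Consequently, for $0\leq\ell<k$,
\[
\Gamma_\ell\preceq Q_\ell\big[\Delta_{\ell+1}\sigma\,(\Delta_{\ell+1}\sigma)^\intercal\big]+k^2b^{-2}I .
\]
Restrict to the coordinates in $B$, and bound the norm of the first matrix on the right by its trace. Then \eqref{inner_product} yields
\begin{equation}\label{step1}
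Qv_\ell\leq2\big(f(\ell+1)-f(\ell)\big)+\frac{2k^2}{b^2n}.
\end{equation}

\emph{Step 2: the second term.} For $1\leq j\leq k$, put $y_j=(\lambda_{j,B}|B|)^{-1}\sum_{x\in B}\eta_{j,x}\sigma_x$. Differentiate $e^{\zeta_jX_{j-1}}=\EE_{\eta_j}e^{\zeta_jX_j}$ in $\lambda_{j,B}$ and integrate by parts in $\eta_j$. With \eqref{field_hessian} and $a_k=1$, this gives
\begin{equation}\label{level_energy}
Q_{j-1}y_j=\frac1{|B|}\sum_{x\in B}G_{j-1}(x,x)+\zeta_ja_{j-1}=1-\frac1k\sum_{i=j}^{k-1}Q_{j-1}a_i\in[0,1].
\end{equation}
As a function of $\lambda_{j,B}\in[b,2b]$, the quantity $X_0$ thus has first derivative $\lambda_{j,B}|B|Qy_j\in[0,2b|B|]$. By \eqref{derivatives}, its second derivative is at least $k^{-1}b^2|B|^2\Var_Qy_j$. Averaging over $\lambda_{j,B}$ shows
\[
\EE\Var_Qy_j\leq\frac{2k}{b^2n}.
\]
For $j<k$, \eqref{level_energy} implies $Q_{j-1}a_j=kQ_{j-1}(y_{j+1}-y_j)$. Therefore $\EE\Var_Q(Q_{j-1}a_j)\leq8k^3/(b^2n)$, and the same bound is trivial for $j=k$. The difference $Q_{j-1}a_j-a_{j-1}$ lies in $[0,1]$ and has mean $f(j)-f(j-1)$. Hence
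\begin{equation}\label{step2}
\EE\Var_Qa_{j-1}\leq\frac{16k^3}{b^2n}+2\EE\big(f(j)-f(j-1)\big).
\end{equation}
Insert \eqref{step1} and \eqref{step2} in \eqref{rho_def}. The increments of $f$ telescope, leaving $\EE\rho_B\leq4/k+18k^3/(b^2n)$.
\end{proof}

We next show that the energy of a block determines the first two moments of its overlap, sample by sample. Define
\[
e_{B,p}=\frac{p\,QY_{B,p}}{\sqrt{t_p}\,N\pi_B},\qquad p=1,2 .
\]

\begin{lemma}\label{lem:energy}
For all $k\geq1$ and $b\geq0$, we have $\EE e_{B,p}=1-\EE\la R_B^p\ra$ and
\[
\Av\EE\big|e_{B,p}-1+\la R_B^p\ra\big|\leq C\big(\rho^{1/3}+(tn)^{-1/2}\big).
\]
\end{lemma}

\begin{proof}
Write $\sqrt{t_p}\,Y_{B,p}=\sqrt v\,g\cdot\psi(\sigma)$. Here $g$ is a standard Gaussian vector, $v=t_pN\pi_B/p\geq tn/2$, and the unit vectors $\psi(\sigma)$ satisfy $\psi(\sigma^1)\cdot\psi(\sigma^2)=R_B^p$. By \eqref{derivatives}, the derivatives of $X_0$ in $g$ are
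\[
\nabla X_0=\sqrt v\,Q\psi,\qquad\nabla^2X_0=vT,\qquad T:=\sum_{j=1}^k\zeta_j\,Q\big[\Delta_j\psi\,(\Delta_j\psi)^\intercal\big].
\]
We have $e_{B,p}=g\cdot\nabla X_0/v$, and $\tr T=1-\la R_B^p\ra$ by \eqref{two_replicas}. Integration by parts shows that $g\cdot\nabla X_0-\tr\nabla^2X_0$ has mean zero and second moment $\EE|\nabla X_0|^2+\EE\|\nabla^2X_0\|_{\rm F}^2$. This proves the first claim, and also
\[
\EE\big(e_{B,p}-1+\la R_B^p\ra\big)^2\leq v^{-1}+\EE\|T\|_{\rm F}^2 .
\]

Fix $0\leq\ell<k$. The terms of $T$ with $j\leq\ell$ have total trace at most $\ell/k$. The sum of the others is at most $Q[\Cov_{Q_\ell}\psi]$ in the semidefinite order. By the equality in \eqref{inner_product}, and because $x\mapsto x^p$ is $2$-Lipschitz on $[-1,1]$, we have $\|\Cov_{Q_\ell}\psi\|_{\rm F}^2\leq4v_{B,\ell}$. Thus
\[
\|T\|_{\rm F}^2\leq2(\ell/k)^2+8Qv_{B,\ell}.
\]
For $\vartheta\in(0,1]$, average this over the integers $0\leq\ell<\vartheta k$ to get $\|T\|_{\rm F}^2\leq2\vartheta^2+8\rho_B/\vartheta$. Now apply $\Av\EE$ and let $\vartheta\to\rho^{1/3}$.
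\end{proof}

\subsection{Comparison of two scales}
Let $s_B$ be the standard deviation of $R_B$ under $\la\cdot\ra$, and let $\bar s=\Av s_B$. The next result bounds the effect of a stronger perturbation by the block fluctuations under a weaker one. It is important that the bound involves $\bar s^2$ and not the larger quantity $\Av s_B^2$.

\begin{prop}\label{prop:tangent}
Let $0<\eps\leq1/8$, $tn\geq\eps^{-11}$, and $\delta=\eps^3t$. Compute $\bar s$ and $\rho$ with any $q\in[0,1]$ and any $\tau,k,b$ such that $\tau\leq\eps\delta$ and $kb^2\leq\eps\delta$. Then
\[
S^\mu(\delta)\leq C\big(\EE\bar s^2+\eps+\eps^{-1}\rho^{1/3}\big).
\]
\end{prop}

\begin{proof}
Call $\omega=(w_B,q_B)_B$ a \emph{profile} if each $w_B\in[\eps/2,4/\eps]$ is an integer power of $2$, each $q_B$ belongs to $\eps\Z\cap[0,1]$, and $\Av w_B^{-1}\leq1$. There are at most $(C/\eps^2)^{N/n}$ profiles. Associate with $\omega$ the covariance
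\[
c^\omega=c^t+c_{\tau,q}+\frac{\delta N}2\Av\big[w_B(R_B-q_B)^2\big].
\]
We realize it with the \emph{same} processes as in \eqref{block_hamiltonian}, by changing the coefficient of $Y_{B,p}$ to $\sqrt{t_p+x_{B,p}}$, where
\[
x_{B,1}=-\delta w_Bq_B,\qquad x_{B,2}=\delta w_B,\qquad|x_{B,p}|\leq4\delta/\eps\leq t/16 .
\]
Let $Z^\omega$ and $X_0^\omega$ be the resulting versions of $Z$ and $X_0$. Put $\Phi^\omega=N^{-1}(\log Z^\omega-c^\omega(\sigma,\sigma)/2)$. Define $\Phi$ in the same way from $Z$ and $c^t+c_{\tau,q}$, so that
\begin{equation}\label{base_value}
\EE\Phi=F_q(\tau)\geq F(0)-\eps\delta .
\end{equation}

\emph{Step 1: an upper bound on $\Phi^\omega$.} Let $\tilde q=\Av q_B$. By Cauchy--Schwarz,
\[
(R-\tilde q)^2\leq\Av\big[w_B(R_B-q_B)^2\big],
\]
so $c^\omega\geq c^t+c_{\delta,\tilde q}$. For each fixed $\omega$, \eqref{comparison} now gives $\EE\Phi^\omega\leq F(0)-\delta S^\mu(\delta)/4$. Each $\Phi^\omega$ is a Lipschitz function of standard normals with constant $\sqrt{2t/N}$. By Gaussian concentration and a union bound,
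\begin{equation}\label{upper}
\EE\max_\omega\Phi^\omega\leq F(0)-\frac\delta4S^\mu(\delta)+C\sqrt{\frac{t\log(1/\eps)}n}\leq F(0)-\frac\delta4S^\mu(\delta)+C\eps\delta .
\end{equation}

\emph{Step 2: a lower bound on $\Phi^\omega$.} Convexity of $X_0$ gives, for every sample and every $\omega$,
\[
\frac{X_0^\omega-X_0}N\geq\sum_{p=1}^2\frac1p\Av\Big[\sqrt{t_p}\big(\sqrt{t_p+x_{B,p}}-\sqrt{t_p}\big)e_{B,p}\Big].
\]
The factor multiplying $e_{B,p}$ is at most $4\delta/\eps$ in absolute value. It differs from $x_{B,p}/2$ by at most $Cx_{B,p}^2/t\leq C\eps\delta$. First replace $e_{B,p}$ by $1-\la R_B^p\ra$, and then replace this factor by $x_{B,p}/2$. The right side becomes
\[
\frac\delta4\Av\Big[w_B\big((1-q_B)^2-\la(R_B-q_B)^2\ra\big)\Big].
\]
The terms $(1-q_B)^2$ exactly cancel the change in normalization from $\Phi$ to $\Phi^\omega$. Using \eqref{probe_cost} and Lemma \ref{lem:energy}, we obtain
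\begin{equation}\label{lower}
\Phi^\omega\geq\Phi-\frac\delta4\Av\big[w_B\la(R_B-q_B)^2\ra\big]-\mathcal E,\qquad\EE\,\mathcal E\leq C\delta\big(\eps+\eps^{-1}\rho^{1/3}\big),
\end{equation}
where the random variable $\mathcal E$ does not depend on $\omega$.

\emph{Step 3: choice of profile.} For each sample, choose $q_B$ within $\eps$ of $\la R_B\ra\in[0,1]$, and let $w_B$ be the power of $2$ satisfying
\[
\frac{\bar s+\eps}{s_B+\eps}\leq w_B<2\,\frac{\bar s+\eps}{s_B+\eps}.
\]
Since $0\leq s_B\leq1$, this is a profile. Moreover $\la(R_B-q_B)^2\ra\leq(s_B+\eps)^2$, and so
\[
\Av\big[w_B\la(R_B-q_B)^2\ra\big]\leq2(\bar s+\eps)^2 .
\]
The proposition follows from \eqref{base_value}, \eqref{upper}, and \eqref{lower}.
\end{proof}

It remains to show that the fluctuations of different blocks cannot cancel in the total overlap. This is where we use that every $f_B$ is nondecreasing in the same variable $\ell$. The following lemma is proved in Appendix \ref{appendix}.

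\begin{lemma}\label{lem:monotone}
Let $\ell$ be uniform on $\{0,\dots,k-1\}$, where $k\geq2$. For any nondecreasing functions $f_B$,
\[
\big(\Av\sd_\ell f_B\big)^2\leq8(1+\log k)\Var_\ell(\Av f_B).
\]
\end{lemma}

\begin{prop}\label{prop:descent}
If $0<\eps\leq1/8$, $tn\geq\eps^{-40}$, and $\delta=\eps^3t$, then
\[
S^\mu(\delta)\leq C\log(1/\eps)\big(S^\mu(\eps\delta)+\eps\big).
\]
\end{prop}

\begin{proof}
Let $q$ attain the minimum defining $S^\mu(\eps\delta)$. Divide $[\eps\delta/2,\eps\delta]$ into $\lceil1/\eps\rceil$ intervals of equal length $\delta'\in[\eps^2\delta/4,\eps^2\delta/2]$. Since $F_q$ is nonincreasing, one of them, say $[\tau-\delta',\tau]$, satisfies
\begin{equation}\label{pigeonhole}
F_q(\tau-\delta')-F_q(\tau)\leq\frac{\delta'}2S^\mu(\eps\delta).
\end{equation}
We work at this pair $(\tau,q)$, with $k=\lceil\eps^{-6}\rceil$ and $kb^2=\eps^3\delta$. Then $kb^2n\geq\eps^{-34}\geq k^5$, so Lemma \ref{lem:sync} gives $\rho\leq22\eps^6$.

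Integration by parts, as in Lemma \ref{lem:energy}, shows that
\[
\EE\,QY_\Lambda=\frac{N\sqrt\tau}2\big(1-\EE\la R^2\ra\big),\qquad\sum_B\EE\,QY_{B,1}=N\sqrt{t_1}\big(1-\EE\la R\ra\big).
\]
Replacing $\tau$ by $\tau-\delta'$ changes the corresponding coefficients in \eqref{block_hamiltonian} to $\sqrt{\tau-\delta'}$ and $\sqrt{t_1+\delta'q}$. By convexity, the resulting change in $\EE X_0/N$ is at least
\[
-\frac{\delta'}4\big(1-\EE\la R^2\ra\big)+\frac{\delta'q}2\big(1-\EE\la R\ra\big)-\frac{C(\delta')^2}\tau .
\]
The normalization contributes another $\delta'(1-q)^2/4$. By \eqref{probe_cost},
\[
F_q(\tau-\delta')-F_q(\tau)\geq\frac{\delta'}4\EE\la(R-q)^2\ra-\frac{C(\delta')^2}\tau-2kb^2 .
\]
Combining this with \eqref{pigeonhole} gives
\begin{equation}\label{global_variance}
\EE\la(R-q)^2\ra\leq2S^\mu(\eps\delta)+C\eps .
\end{equation}

Now $s_B^2=\Var_\ell f_B+\rho_B$. Also, $\Av f_B(\ell)$ is the mean of $R$ given $\ell$, so its variance is at most $\la(R-q)^2\ra$. Lemma \ref{lem:monotone} therefore implies
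\[
\EE\bar s^2\leq16(1+\log k)\,\EE\la(R-q)^2\ra+2\rho .
\]
Substitute this and \eqref{global_variance} into Proposition \ref{prop:tangent}.
\end{proof}

\section{Divergence of susceptibility}\label{sec:proof}

We return to the Hamiltonian \eqref{hamiltonian}. Say that it \emph{contains} a frame at strength $t$ if $t\leq u$ and
\begin{equation}\label{contains}
K(x-y)\geq\frac tJ\sum_{B\ni x,y}\frac1{|B|}\qquad\text{for all distinct }x,y\in\Lambda .
\end{equation}
In that case, up to a term independent of $\sigma$, $H$ has the law of a sum $H_{\rm rest}+H_{c^t}$ of two independent processes. We may therefore apply Section \ref{sec:scales} conditionally on $\mu=e^{H_{\rm rest}}$.

\begin{cor}\label{cor:scales}
There is an absolute constant $C_0\geq1$ such that the following holds. Suppose $H$ contains an $n$-frame at strength $t$, and let $0<\eps\leq1/8$.
\begin{itemize}
\item[(a)] If $tn\geq\eps^{-40}$, then $S(\eps^3t)\leq C_0\log(1/\eps)\big(S(\eps^4t)+\eps\big)$.
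\item[(b)] If $tn\geq\eps^{-11}$, then $S(\eps^3t)\leq C_0(\eps+\eps^{-1}V^{1/6})$, where
\[
V=\Av\Big[|B|^{-2}\sum_{x,y\in B}\EE\,\Gamma_{xy}^2\Big].
\]
\end{itemize}
\end{cor}

\begin{proof}
Let $\eps^4t\leq\tau\leq t$. Up to a constant factor, $\mu_\tau$ has the law of $\mu e^{H'}$, where $H'$ has covariance $c^t-\tau NR$. Furthermore,
\[
S^\mu(\tau)=\min_q\EE\big[D_q(\mu e^{H'},\tau)\,\big|\,\mu\big].
\]
Since $tN\geq tn\geq\eps^{-11}$, Lemma \ref{lem:exchange} with $v=2t$ gives $|S(\tau)-\EE S^\mu(\tau)|\leq C\eps$. Part (a) now follows from Proposition \ref{prop:descent}.

For (b), use Proposition \ref{prop:tangent} with $\tau=0$, $k=1$, and $b=0$. Then $\la\cdot\ra$ is the Gibbs average of the original model, and $s_B^2=\rho_B$. By \eqref{inner_product},
\[
\rho_B\leq\frac2{|B|}\Big(\sum_{x,y\in B}\Gamma_{xy}^2\Big)^{1/2}.
\]
Averaging over $\mu$ and applying Jensen's inequality gives the claim.
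\end{proof}

Let $\bar L=\max(L,1)$ and $J=\lceil1/(\alpha-d)\rceil$. For a power of two $r$ with $2^Jr\leq M$, the \emph{frame based at $r$} consists of $\mathcal D_r,\mathcal D_{2r},\dots,\mathcal D_{2^{J-1}r}$, with $n(r)=r^d/J$. The next lemma, proved in Appendix \ref{appendix}, is where $\alpha<2d$ is essential.

\begin{lemma}\label{lem:frames}
There are $c_1,t_0>0$ and $\theta\in(0,1]$, depending only on $d,\alpha_1,\beta,u$, such that the following holds for all $\alpha\in(d,\alpha_1]$ and $L\geq0$. Let $t(r)=c_1(\bar L/r)^{\alpha-d}$.
\begin{itemize}
\item[(a)] If $\bar L\leq r\leq2^{-J}M$, then $H$ contains the frame based at $r$ at every strength $t\leq t(r)$.
\item[(b)] If $t\leq t_0$ and $r$ is the largest power of two with $t(r)\geq t$, then $r\geq\bar L$ and $n(r)\geq t^{-1-\theta}\geq1$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:low}]
The matrix $(\Gamma_{xy}^2)$ has nonnegative entries, and it is positive semidefinite by the Schur product theorem. These two facts give
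\begin{equation}\label{V_monotone}
2^{-d}V_\Lambda(r)\leq V_\Lambda(2r)\leq V_\Lambda(r).
\end{equation}
It is thus enough to prove \eqref{main_bound} for $r_1\leq r\leq2^{-J}M$, where $r_1$ does not depend on $M$.

\emph{Step 1: choice of constants.} Let $\kappa=\theta/50$. Given $\tau_0\in(0,1)$, define
\[
\tau_i=\tau_0^{(1+\kappa)^i},\qquad\eps_i=\tau_i^\kappa,\qquad\hat t_i=\tau_i^{1-3\kappa},\qquad\Pi_j=\prod_{i<j}C_0\log(1/\eps_i).
\]
Then $\eps_i^3\hat t_i=\tau_i$, $\eps_i^4\hat t_i=\tau_{i+1}$, and $\hat t_i^{-\theta}\geq\eps_i^{-40}$. With $y=\kappa\log(1/\tau_0)$,
\[
\sum_{i\geq0}\Pi_{i+1}\eps_i=\sum_{i\geq0}(C_0y)^{i+1}(1+\kappa)^{i(i+1)/2}e^{-y(1+\kappa)^i}.
\]
This series converges. Each term decreases to zero in $y$ once $y\geq\sup_i(i+1)(1+\kappa)^{-i}$, so the sum vanishes as $\tau_0\to0$. Let $s_*$ be as in Proposition \ref{prop:start}. Choose $\tau_*<\min(u,1)$ so that whenever $\tau_0\leq\tau_*$, the sum is at most $s_*/2$, $\eps_0\leq1/8$, and $\hat t_0\leq t_0$. This choice does not depend on $\alpha$ or $L$. Let $\gamma_0$ be given by Proposition \ref{prop:start} with $\tau_-=\tau_*^{1+\kappa}$. From here on, $\alpha$ and $L$ satisfy \eqref{spread}, constants may depend on them, and $M$ is large.

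\emph{Step 2: iteration.} Let $r\leq2^{-J}M$ be a large power of two. There are $j\geq0$ and $\tau_0\in(\tau_*^{1+\kappa},\tau_*]$ such that $\hat t_j=t(r)$. Since $t(r)$ is a constant times a power of $r$, we have $j+1\leq C\log\log r$.

For each $i\leq j$, Lemma \ref{lem:frames} provides an $n$-frame, based at a scale no larger than $r$, which $H$ contains at strength $\hat t_i$ and which satisfies $\hat t_in\geq\eps_i^{-40}$. Corollary \ref{cor:scales}(a) gives
\[
S(\tau_i)\leq C_0\log(1/\eps_i)\big(S(\tau_{i+1})+\eps_i\big),\qquad0\leq i\leq j .
\]
Hence $s_*\leq S(\tau_0)\leq\Pi_{j+1}S(\tau_{j+1})+s_*/2$. Since $\log\Pi_{j+1}\leq C(j+1)^2$, there is a constant $C_1>0$ such that
\begin{equation}\label{S_lower}
S(\tau_{j+1})\geq s:=\exp\big(-C_1(\log\log r)^2\big).
\end{equation}

\emph{Step 3: return to the unperturbed model.} Put $\eps=s/(8C_0)$ and $t=\tau_{j+1}/\eps^3$. The number $\eps_j$ decays like a power of $r$, so $\eps\geq\eps_j$ for large $r$. It follows that
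\[
t\leq\eps_j\hat t_j\leq t(r),\qquad t\,n(r)\geq\eps_j^4\,\hat t_j\,n(r)\geq\eps_j^{-36}\geq\eps^{-11}.
\]
We can therefore apply Corollary \ref{cor:scales}(b) to the frame based at $r$. For this frame, \eqref{V_monotone} gives $V=J^{-1}\sum_{i<J}V_\Lambda(2^ir)\leq V_\Lambda(r)$. By \eqref{S_lower},
\[
s\leq\frac s8+\frac{8C_0^2}sV_\Lambda(r)^{1/6}.
\]
Thus $V_\Lambda(r)\geq cs^{12}$ for an absolute constant $c>0$, which proves \eqref{main_bound}. Taking $r=M$ in \eqref{main_bound} gives the bound on $\chi_\Lambda$.
\end{proof}

\appendix

\section{Proofs of Lemmas \ref{lem:kac}, \ref{lem:monotone}, and \ref{lem:frames}}\label{appendix}

Recall that $\bar L=\max(L,1)$. Uniformly in $\alpha\in(d,2d)$ and $L\geq0$, with constants depending only on $d$,
\begin{equation}\label{kernel_size}
\varphi_L(x)\asymp(\bar L+|x|)^{-\alpha}\quad(x\neq0),\qquad\sum_{x\neq0}\varphi_L(x)\asymp\frac{\bar L^{d-\alpha}}{\alpha-d}.
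\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:kac}]
Regard $K$ as a symmetric matrix indexed by $\Lambda$, and let $\xi_x=\sigma^1_x\sigma^2_x$. Then $c_K=\frac12\xi^\intercal K\xi+uNR$.

We start with the lower bound. For $L\geq1$, the function $\varphi_L$, including its value $L^{-\alpha}$ at the origin, is a positive multiple of
\[
\int_0^\infty s^{\alpha/2-1}e^{-sL^2}e^{-s|x|^2}\,ds .
\]
It is therefore positive definite. For $L<1$ and $x\neq0$, we have $|\varphi_L(x)-\varphi_1(x)|\leq C|x|^{-d-2}$, which is summable. In both cases, \eqref{kernel_size} gives
\[
K\succeq-C(\alpha-d)\bar L^{-d}I\succeq-C\gamma I .
\]
Since $K$ is summable with total mass $\beta^2$, we also have $\|K\mathbf 1-\beta^2\mathbf 1\|_1=o(N)$. With $\xi'=\xi-R\mathbf 1$, so that $|\xi'|^2\leq N$,
\[
\xi^\intercal K\xi=(\xi')^\intercal K\xi'+2R\,\xi^\intercal K\mathbf 1-R^2\,\mathbf 1^\intercal K\mathbf 1\geq\beta^2NR^2-C\gamma N-o(N).
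\]

For the upper bound, let $e$ be a unit coordinate vector. The mean value theorem and \eqref{kernel_size} give
\[
\sum_{x\in\Z^d}|K(x+e)-K(x)|\leq C(\alpha-d)\bar L^{\alpha-d}\Big(\bar L^{-\alpha}+\sum_{x\in\Z^d}(\bar L+|x|)^{-\alpha-1}\Big)\leq C\gamma .
\]
Let $P$ be the projection that averages over the cubes of $\mathcal D_{r_0}$. By the last display, each row of $K-KP$ has $\ell^1$ norm at most $Cr_0\gamma$. Since $\|K\|_{\rm op}\leq\beta^2$,
\[
\xi^\intercal K\xi=(P\xi)^\intercal KP\xi+(\xi+P\xi)^\intercal(K-KP)\xi\leq\beta^2\sum_{B\in\mathcal D_{r_0}}|B|R_B^2+Cr_0\gamma N .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:monotone}]
For $0\leq j\leq k$, let $b_j=\sqrt{(j/k)(1-j/k)}$ be the standard deviation of $\mathbf 1_{\{\ell\geq j\}}$. Define $\phi(\ell)=k(b_\ell-b_{\ell+1})$. Then $\phi$ has mean zero, and $\Cov_\ell(\mathbf 1_{\{\ell\geq j\}},\phi)=b_j$. A nondecreasing function $f$ is a constant plus a nonnegative combination of these indicators. The triangle inequality therefore gives $\sd_\ell f\leq\Cov_\ell(f,\phi)$. The right side is linear in $f$, so
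\[
\Av\sd_\ell f_B\leq\Cov_\ell(\Av f_B,\phi)\leq\sd_\ell(\Av f_B)\,\sd_\ell\phi .
\]
Finally, $|b_{\ell+1}^2-b_\ell^2|\leq1/k$ and $(b_\ell+b_{\ell+1})^2\geq\min(\ell+1,k-\ell)/(4k)$. Hence
\[
\Var_\ell\phi=k\sum_{\ell=0}^{k-1}(b_{\ell+1}-b_\ell)^2\leq\sum_{\ell=0}^{k-1}\frac4{\min(\ell+1,k-\ell)}\leq8(1+\log k).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:frames}]
Let $x\neq y$ share a block of the frame, and let $2^ir$ be the side of the smallest such block. The right side of \eqref{contains} is at most $2tJ^{-1}(2^ir)^{-d}$. We have $\alpha-d\geq1/J$ and $i(\alpha-d)\leq1$. Since $r\geq\bar L$, \eqref{kernel_size} gives
\[
K(x-y)\geq c\beta^2(\alpha-d)\bar L^{\alpha-d}(2^ir)^{-\alpha}\geq\frac{c\beta^2}{2J}\Big(\frac{\bar L}r\Big)^{\alpha-d}(2^ir)^{-d},
\]
where $c=c(d)>0$. This proves (a) with $c_1=\min(c\beta^2/4,u)$.

For (b), let $y=c_1/t$ and $D=d/(\alpha-d)$. Then $D\geq D_1:=d/(\alpha_1-d)>1$ and $J\leq2D$. The chosen $r$ is at least $\frac12\bar Ly^{D/d}$, which is at least $\bar L$ when $y\geq2^d$. If also $y\geq e$, then $y^D/D$ is increasing in $D\geq1$, and so
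\[
n(r)\geq\frac{y^D}{2^{d+1}D}\geq\frac{y^{D_1}}{2^{d+1}D_1}.
\]
Taking $\theta=\min(1,(D_1-1)/2)$ and $t_0\leq1$ sufficiently small proves (b).
\end{proof}

\end{document}
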